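\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\Int}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ocap}{\mathrm{ocap}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Fol}{\textup{F\o l}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CX}{\mathrm{C}(X)\rtimes\Gamma}

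\begin{document}

\title[F{\o}lner functions and the uniform Rokhlin property]{F{\o}lner functions, the uniform Rokhlin property, and the Phillips--Toms conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a finitely generated infinite group whose F{\o}lner function is bounded, along a subsequence, by a tower of exponentials of fixed height. It is shown that every free minimal action of $\Gamma$ on a compact metrizable space $X$ has the uniform Rokhlin property. Nothing is assumed on the algebraic structure of $\Gamma$ or on the dimension of $X$. Consequently, for these actions, mean dimension zero is equivalent to the small boundary property, and the comparison radius of $\CX$ is at least half of the mean dimension.

If $\Gamma$ also has the Liouville property, Cuntz comparison of open sets is shown to hold as well, and so the Phillips--Toms conjecture $\rc(\CX)=\frac12\mdim(X,\Gamma)$ is true for all free minimal actions of $\Gamma$. The main tools are an isoperimetric inequality for chains of subgroups and a rounding procedure for gradient flows.
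\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let a countable amenable group $\Gamma$ act freely and minimally on a compact metrizable space $X$. Two numbers measure the dimension growth of this system. One is dynamical, the mean dimension $\mdim(X,\Gamma)$ of Gromov and Lindenstrauss--Weiss (\cite{LW}). The other is C*-algebraic, Toms's radius of comparison (\cite{Toms}) of the crossed product. The conjecture of Phillips and Toms predicts that
\begin{equation}\label{PT}
\rc(\CX)=\frac12\mdim(X,\Gamma).
\end{equation}
A related conjecture is that mean dimension zero is equivalent to the small boundary property. This was proved for $\Int$ in \cite{Lind} and for $\Int^d$ in \cite{GLT}. Both conjectures are discussed in \cite{STW}.

In \cite{Niu}, Niu isolated two properties of $(X,\Gamma)$:
\begin{itemize}
\item the {\em uniform Rokhlin property (URP)}, which asks for disjoint open towers with F{\o}lner shapes which almost fill $X$ for all invariant measures at once;
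\item {\em Cuntz comparison of open sets (COS)}, which asks that an open set which is much smaller than another one in measure be dominated by a fixed multiple of it in the Cuntz semigroup.
\end{itemize}
He proved that together they imply the inequality ``$\leq$'' in \eqref{PT}, and he verified them for $\Int$ and, in \cite{Niu-Zd}, for $\Int^d$. He also showed that the (URP) alone makes mean dimension zero equivalent to the small boundary property (\cite{Niu-Z}). The inequality ``$\geq$'' was recently obtained for $\Int$ in \cite{OAI}, and Elliott and Niu (\cite{EN}) extended it to all free minimal systems with the (URP). So both conjectures now turn on the question of which systems have the (URP) and the (COS).

For finite-dimensional $X$, both properties hold for every amenable group, by the work of Kerr--Szab\'o (\cite{KS}) and Glasner--Liu (\cite{GL}). For arbitrary $X$, the most general result in the literature that we know of is due to Naryshkin (\cite{Nar}). It covers the groups with finite conjugacy classes. Naryshkin also pointed out the obstacle to going further. A free minimal system has marker sets, that is, open sets which meet every orbit and have many disjoint translates. But if $\Gamma$ has infinite conjugacy classes, a translate of such a set need not have the same disjointness. He asked whether markers can still suffice, suspecting that they do not (\cite[Problem F]{Nar}).

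In this paper it is shown that they do suffice, under a weak quantitative form of amenability. Call a finitely generated infinite group {\em tame} if there is $h$ such that its F{\o}lner function satisfies $\Fol(n)\leq\exp_h(n)$ for infinitely many $n$, where $\exp_h$ is the $h$-fold iterated exponential.

\begin{thmA}[Theorem \ref{main-URP} and Corollary \ref{cor-tame}]
Let $\Gamma$ be tame, and let $(X,\Gamma)$ be free and minimal. Then $(X,\Gamma)$ has the (URP). Hence it has the small boundary property if and only if $\mdim(X,\Gamma)=0$, and
$$\rc(\CX)\geq\frac12\mdim(X,\Gamma),$$
with equality if $(X,\Gamma)$ has the (COS).
\end{thmA}

Tameness is a quasi-isometry invariant, and it is preserved by wreath products and by passing to infinite quotients and infinite finitely generated subgroups. Finitely generated solvable groups, groups generated by bounded automata, and many infinite simple groups are tame (Example \ref{examples}).

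The (COS) is then deduced from the (URP) for groups with the Liouville property. This gives the conjecture itself.

\begin{thmA}[Theorem \ref{main-PT}]
Let $\Gamma$ be tame and Liouville. Then \eqref{PT} holds for every free minimal system $(X,\Gamma)$. Moreover, $\CX$ has stable rank one, and it is $\mathcal Z$-stable if and only if $\mdim(X,\Gamma)=0$.
\end{thmA}

For example, both hypotheses hold as soon as the entropy of the lazy simple random walk at time $n$ is at most $n/\log\log\cdots\log n$, with any fixed number of logarithms.

Let us describe the proof of the first theorem. A function supported on a marker set generates a factor of $X$ of small dimension. This factor may have large stabilizers, and the task is to remove them while keeping the dimension small. One can stop an element $g$ from fixing a point by recording, at that point, a vector which distinguishes $x$ from $gx$. To record it everywhere is too expensive. Instead it is recorded near a sparse set, one piece at a time, and only where $g$ still acts almost trivially. Along each orbit this produces a long strictly decreasing chain of subgroups. It is shown in Section \ref{sec-iso} that one round of this procedure makes the F{\o}lner sets of the Schreier graphs exponentially larger, wherever fixed points of $g$ survive. They cannot be larger than the F{\o}lner sets of $\Gamma$. So, after $h+1$ rounds, few fixed points are left (Theorem \ref{almost-free}). Towers are built from the resulting factors in Section \ref{sec-URP}.

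\begin{rem}
The conjectures are not settled here for all amenable groups. There are finitely generated amenable groups with arbitrarily fast F{\o}lner functions (\cite{Er2}, \cite{BZ}). Those which are not tame, as well as infinitely generated groups, are not covered (see Remark \ref{why-tame}). For tame groups which are not Liouville, the (COS) is not proved in this paper.
\end{rem}

\section{Notation and preliminaries}

\subsection{Topological dynamical systems}
Throughout, $X$ is a nonempty compact metrizable space and $\Gamma$ is a finitely generated infinite amenable group acting on $X$ from the left. The letter $\mu$ always denotes an invariant Borel probability measure. For an open set $U$, fix a continuous function $\varphi_U\geq 0$ with $U=\{\varphi_U>0\}$. The closed support of a function $f$ is $\supp f$, and $t_\pm=\max\{\pm t,0\}$.

A nonempty finite set $F\subseteq\Gamma$ is $(K,\eps)$-invariant if $\abs{KF\,\Delta\,F}<\eps\abs F$. With $(F_n)$ a F{\o}lner sequence, the orbit capacity of $E\subseteq X$ is
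$$\ocap(E)=\lim_{n\to\infty}\frac{1}{\abs{F_n}}\sup_{x\in X}\abs{\{\gamma\in F_n:\gamma x\in E\}}.$$

\begin{rem}\label{Dini}
One has $\mu(E)\leq\ocap(E)$ for Borel sets $E$, and $\ocap(E)=\max_\mu\mu(E)$ for closed sets $E$. If bounded upper semicontinuous functions $u_n$ decrease to a bounded function $u$, then $\max_\mu\int u_n\,d\mu$ decreases to $\max_\mu\int u\,d\mu$, by compactness of the set of invariant measures.
\end{rem}

\begin{defn}[\cite{Niu}]
The system $(X,\Gamma)$ has the (URP) if, for all $(K,\eps)$, there are open sets $V_1,\dots,V_r\subseteq X$ and $(K,\eps)$-invariant sets $\Gamma_1,\dots,\Gamma_r\subseteq\Gamma$ such that the sets $\gamma V_i$, $\gamma\in\Gamma_i$, $1\leq i\leq r$, are pairwise disjoint and the complement of their union has orbit capacity less than $\eps$. By \cite[Lemma 3.2]{Niu}, one may equivalently ask for closed bases $V_i$.

The system has the {\em marker property} if, for every finite $F\subseteq\Gamma$, there is an open set $U$ with $\Gamma U=X$ such that the sets $\gamma U$, $\gamma\in F$, are pairwise disjoint.
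\end{defn}

For such a set $U$ one has $\mu(U)\leq 1/\abs F$. By compactness, there are $c>0$ and a finite set $B\subseteq\Gamma$ with $B\{\varphi_U\geq c\}=X$. Every free minimal system has the marker property.

\subsection{F{\o}lner functions and random walks}
Let $S$ be a finite symmetric generating set of $\Gamma$, with word length $\abs{\,\cdot\,}$. Balls are centred at the identity. For a finite subset $C$ of a $\Gamma$-set, put
$$\partial C=\{(v,s)\in C\times S: sv\notin C\}.$$
If $m\geq 0$ is a finitely supported function on a $\Gamma$-set, then
\begin{equation}\label{coarea}
\int_0^\infty\abs{\partial\{m>t\}}dt=\sum_{v}\sum_{s\in S}(m(v)-m(sv))_+.
\end{equation}

\begin{defn}
The F{\o}lner function of $\Gamma$ is
$$\Fol(n)=\min\{\abs T: \varnothing\neq T\subseteq\Gamma,\ \abs{\partial T}\leq\abs T/n\}.$$
Put $\exp_0(n)=n$ and $\exp_{h+1}(n)=2^{\exp_h(n)}$. The group $\Gamma$ is {\em tame} if there is $h$ such that $\Fol(n)\leq\exp_h(n)$ for infinitely many $n$.

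The group $\Gamma$ is {\em Liouville} if it has a symmetric probability measure $\nu$, with finite generating support, such that every bounded function $u$ satisfying $u(\gamma)=\sum_s\nu(s)u(\gamma s)$ for all $\gamma$ is constant.
\end{defn}

A change of generating set changes $\abs{\partial T}$ by a bounded factor, so tameness does not depend on $S$.

\begin{example}\label{examples}
The following facts are not used in the proofs.
\begin{enumerate}
\item F{\o}lner functions do not increase asymptotically on passing to quotients or finitely generated subgroups, and a wreath product adds at most one exponential (see \cite{Er1}). By the Magnus embedding, all finitely generated infinite virtually solvable groups are therefore tame. Polycyclic groups, and the lamplighter groups over $\Int$ and $\Int^2$, are also Liouville (\cite{Kai}, \cite{KV}).
\item Let $\nu$ be symmetric with support $S\ni e$. Suppose the entropy $H_n$ of $\nu^{*n}$ is at most $n/\log^{(h)}n$ for infinitely many $n$, where $\log^{(h)}$ is an iterated logarithm. Then $\Gamma$ is Liouville (\cite{KV}). Since $H_{n+1}-H_n\leq H_n/n$, Pinsker's inequality gives $\|s\nu^{*n}-\nu^{*n}\|_1=O(\sqrt{H_n/n})$ for $s\in S$. By \eqref{coarea}, the ball of radius $n$ contains a set $T$ with $\abs{\partial T}/\abs T=O(\sqrt{H_n/n})$. So $\Gamma$ is tame. This applies to groups of growth at most $\exp(n^\alpha)$, $\alpha<1$, and to the simple groups of \cite{MB}.
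\item Infinite groups generated by bounded automata, such as the Basilica group, are tame (\cite{BKN}) and Liouville (\cite{AAMV}).
\end{enumerate}
\end{example}

\subsection{Comparison}
Write $a\precsim b$ for Cuntz subequivalence, and $\mathrm d_\tau(a)=\lim_n\tau(a^{1/n})$ for a tracial state $\tau$. The radius of comparison $\rc(\CX)$ is the infimum of the $r>0$ such that positive matrices $a,b$ over $\CX$ satisfy $a\precsim b$ whenever $\mathrm d_\tau(a)+r<\mathrm d_\tau(b)$ for all $\tau$.

\begin{defn}[\cite{Niu}]
The system $(X,\Gamma)$ has the (COS) if there are $\lambda>0$ and $m\in\mathbb N$ such that $\varphi_E\precsim\varphi_F\otimes1_m$ in $\CX$ whenever $E,F$ are open and $\mu(E)<\lambda\mu(F)$ for all $\mu$.
\end{defn}

For $A$ closed and $B$ open, write $A\prec B$ if $A$ is covered by finitely many open sets $O_i$ which have pairwise disjoint translates $\gamma_iO_i\subseteq B$. In this case, every positive $\varphi\in\mathrm C(X)$ supported in $A$ satisfies
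\begin{equation}\label{to-Cuntz}
\varphi\precsim\bigoplus_i\varphi_{O_i}\precsim\bigoplus_i\varphi_{\gamma_iO_i}\precsim\varphi_B.
\end{equation}
The system has {\em dynamical comparison} if $A\prec B$ whenever $\mu(A)<\mu(B)$ for all $\mu$.

The following known results will be used.

\begin{thm}[\cite{KS}; see {\cite[Theorem 3.3]{Niu}}]\label{KS}
A free system with the small boundary property has the (URP). In particular, this holds for a free action on a zero-dimensional compact metrizable space.
\end{thm}

\begin{thm}\label{known}
Let $(X,\Gamma)$ be free and have the (URP).
\begin{enumerate}
\item It has the small boundary property if and only if $\mdim(X,\Gamma)=0$ \textup{(\cite{LW}, \cite{Niu-Z}; see \cite[Theorem 1.3]{Nar})}.
\item If it is minimal, then $\rc(\CX)\geq\frac12\mdim(X,\Gamma)$ \textup{(\cite[Theorem 1.2]{EN})}.
\item If it is minimal and has the (COS), then $\rc(\CX)\leq\frac12\mdim(X,\Gamma)$ \textup{(\cite[Theorem 4.8]{Niu})}, the algebra $\CX$ has stable rank one \textup{(\cite{LN})}, and it is $\mathcal Z$-stable when $\mdim(X,\Gamma)=0$ \textup{(\cite{Niu-Z})}.
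\item Suppose that, for every open $U$ with $\Gamma U=X$ and every $(K,\eps)$, the open towers can be chosen so that their complement $A$ satisfies $A\prec U$. Then $(X,\Gamma)$ has dynamical comparison, and it embeds in the shift on $([0,1]^M)^\Gamma$ whenever $\mdim(X,\Gamma)<M/2$ \textup{(\cite[Section 3.2 and Theorem A]{Nar})}.
\end{enumerate}
\end{thm}

\section{Chains of subgroups and an isoperimetric inequality}\label{sec-iso}

In this section, fix a finite symmetric generating set $S$ and an element $g\in S$. We consider towers of Schreier graphs in which loops labelled $g$ are opened a few at a time. The conclusion is in the spirit of Erschler's lower bound for F{\o}lner functions of wreath products (\cite{Er1}), although no product structure is available here.

\begin{defn}
Let $H\supseteq H'$ be subgroups of $\Gamma$, and let $p\geq1$. A set $K\subseteq\Gamma/H'$ is {\em $p$-split over $H$} if there are subgroups $H=L_0\supseteq L_1\supseteq\cdots\supseteq L_q=H'$ and sets $K_j\subseteq\Gamma/L_j$, $1\leq j\leq q$, such that
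\begin{enumerate}
\item if $v\in K_j$, then $gv\neq v$, but $v$ and $gv$ have the same image in $\Gamma/L_{j-1}$;
\item the image of $K_j$ in $\Gamma/H$ has at most $p$ points;
\item $K$ is the union of the preimages of $K_1,\dots,K_q$.
\end{enumerate}
\end{defn}

The length $q$ does not appear in the next estimate. Families of sets may have repetitions, and $0\log_20=0$.

\begin{lem}\label{one-round}
Let $K\subseteq\Gamma/H'$ be $p$-split over $H$, let $\pi:\Gamma/H'\to\Gamma/H$ be the projection, and let $C\subseteq\Gamma/H'$ be finite. There is a finite family $\mathcal D$ of nonempty finite subsets of $\Gamma/H$ such that
\begin{equation}\label{decomp}
\sum_{D\in\mathcal D}1_D(z)=\abs{C\cap\pi^{-1}(z)}\quad(z\in\Gamma/H),\qquad\sum_{D\in\mathcal D}\abs{\partial D}\leq\abs{\partial C},
\end{equation}
and such that, for every subfamily $\mathcal D'\subseteq\mathcal D$, with $w$ members say, and every $Y\subseteq\Gamma/H$,
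\begin{equation}\label{count}
\abs{C\cap K\cap\pi^{-1}(Y)}\leq\Big(\abs{\partial C}-\sum_{D\in\mathcal D}\abs{\partial D}\Big)+2\sum_{D\in\mathcal D\setminus\mathcal D'}\abs{D\cap Y}+2p\,w\log_2w.
\end{equation}
\end{lem}

\begin{proof}
Assume $C\neq\varnothing$, and use induction on $q$. If $q=0$, then $K=\varnothing$, and $\mathcal D=\{C\}$ works.

Let $q\geq1$, and let $\rho:\Gamma/L_q\to\Gamma/L_{q-1}$ be the projection. Put
$$m(u)=\abs{C\cap\rho^{-1}(u)},\qquad E_l=\{m\geq l\},\quad 1\leq l\leq\max m.$$
Partition $C$ into sets $C_l$ such that $\rho$ maps $C_l$ bijectively onto $E_l$. Let $b$ be the number of $v\in C\cap K_q$ with $gv\notin C$.

For each pair $(u,s)$, at least $(m(u)-m(su))_+$ points $v\in C\cap\rho^{-1}(u)$ satisfy $sv\notin C$. The $b$ boundary pairs $(v,g)$ above lie over pairs $(u,g)$ with $gu=u$, for which this lower bound is zero. So \eqref{coarea} gives
\begin{equation}\label{perimeter}
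b+\sum_l\abs{\partial E_l}\leq\abs{\partial C}.
\end{equation}
Let $K'\subseteq\Gamma/L_{q-1}$ be the union of the preimages of $K_1,\dots,K_{q-1}$. The induction hypothesis, applied to $K'$ and $E_l$, gives a family $\mathcal D_l$. Let $\mathcal D$ be the disjoint union of these families. Then \eqref{decomp} holds.

Now let $\mathcal D'$ and $Y$ be given. Let $w_l$ be the number of members of $\mathcal D'$ in $\mathcal D_l$, and choose $l_0$ with $w_{l_0}$ maximal. Put $Y_1=Y\cap\pi(K_q)$, so that $\abs{Y_1}\leq p$. By \eqref{decomp} for $E_l$,
\begin{equation}\label{light}
n:=\sum_{l\neq l_0}\abs{C_l\cap\pi^{-1}(Y_1)}\leq\sum_{l\neq l_0}\Big(pw_l+\sum_{D\in\mathcal D_l\setminus\mathcal D'}\abs{D\cap Y_1}\Big).
\end{equation}
Each $v\in C\cap K\cap\pi^{-1}(Y)$ satisfies at least one of the following:
\begin{enumerate}
\item[(a)] $v\in C_{l_0}$ and $\rho(v)\in K'$;
\item[(b)] $v\in C_l$ with $l\neq l_0$, $\pi(v)\in Y\setminus Y_1$, and $\rho(v)\in K'$;
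\item[(c)] $v\in C_l$ with $l\neq l_0$, and $\pi(v)\in Y_1$;
\item[(d)] $v\in C_{l_0}\cap K_q$.
\end{enumerate}
There are at most $n$ points of type (c). If $v$ is of type (d) and $gv\in C$, then $gv$ is another point in the same fibre of $\rho$. It therefore lies outside $C_{l_0}$, and it lies over $Y_1$. So there are at most $b+n$ points of type (d).

Bound the points of type (a) by \eqref{count} for $E_{l_0}$ and $Y$, and those of type (b) by \eqref{count} for $E_l$ and $Y\setminus Y_1$. Add $b+2n$, and use \eqref{perimeter} and \eqref{light}. The result is \eqref{count}, with the last term replaced by
$$2p\Big(\sum_lw_l\log_2w_l+\sum_{l\neq l_0}w_l\Big).$$
Since $w_l\leq w/2$ for $l\neq l_0$, this is at most $2p\,w\log_2w$.
\end{proof}

\begin{prop}\label{tower}
Let $B\subseteq\Gamma$ be a ball, and put $p=\abs B$. Let $H_0\supseteq H_1\supseteq\cdots\supseteq H_k$ be subgroups, let $Z\subseteq\Gamma$, and denote by $Z_i$ the image of $Z$ in $\Gamma/H_i$. Assume that, for $i=1,\dots,k$, there is a set $K^{(i)}\subseteq\Gamma/H_i$ such that
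\begin{enumerate}
\item $K^{(i)}$ is $p$-split over $H_{i-1}$;
\item $Z_i\subseteq BK^{(i)}$;
\item the image of $K^{(i)}$ in $\Gamma/H_{i-1}$ is contained in $BZ_{i-1}$.
\end{enumerate}
Let $\beta>0$ and $1\leq N_0<[\Gamma:H_0]$, and put $N_i=2^{\beta N_{i-1}}$. Then every $T\subseteq\Gamma$ with $\abs T\leq N_k$ satisfies
$$\abs{T\cap Z}\leq(5p^2)^k(N_0\abs{\partial T}+\beta\abs T).$$
\end{prop}

\begin{proof}
For subsets $D,W$ of a $\Gamma$-set, with $D$ finite, one has
\begin{equation}\label{nbhd}
\abs{D\cap BW}\leq p\abs{D\cap W}+p\abs{\partial D},
\end{equation}
because a shortest path from a point of $D\cap BW$ to $W$ either stays in $D$ or uses a pair in $\partial D$.

Let us show by induction on $i$ that
\begin{equation}\label{iso}
\abs{C\cap Z_i}\leq(5p^2)^i(N_0\abs{\partial C}+\beta\abs C),\qquad C\subseteq\Gamma/H_i,\ \abs C\leq N_i.
\end{equation}
A nonempty proper subset of $\Gamma/H_0$ has nonempty boundary. This is the case $i=0$.

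Let $i\geq1$ and $a=(5p^2)^{i-1}$. Apply Lemma \ref{one-round} to $K^{(i)}$ and $C$, with $Y=BZ_{i-1}$, and with $\mathcal D'$ the family of those $D\in\mathcal D$ for which $\abs D>N_{i-1}$. Then $w\leq\abs C/N_{i-1}$ and $w\leq N_i$, so $w\log_2w\leq\beta\abs C$. For the remaining sets $D$, the induction hypothesis and \eqref{nbhd} give
$$\abs{D\cap Y}\leq2paN_0\abs{\partial D}+pa\beta\abs D.$$
It follows from \eqref{count} and \eqref{decomp} that
$$\abs{C\cap K^{(i)}}\leq4pa(N_0\abs{\partial C}+\beta\abs C).$$
Since $Z_i\subseteq BK^{(i)}$, another application of \eqref{nbhd} proves \eqref{iso}.

Finally, let $E_l\subseteq\Gamma/H_k$ be the set of cosets containing at least $l$ points of $T$. Then $\sum_l\abs{E_l}=\abs T$ and, as in \eqref{perimeter}, $\sum_l\abs{\partial E_l}\leq\abs{\partial T}$. Also $\abs{T\cap Z}\leq\sum_l\abs{E_l\cap Z_k}$. Summing \eqref{iso} over the sets $E_l$ finishes the proof.
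\end{proof}

\section{Sparse factors which are almost free}

\subsection{Codes}
Fix a finite symmetric generating set $S$.

\begin{defn}
A {\em code} is a finite tuple $f=(f_1,\dots,f_m)$ of continuous real functions on $X$. Its cost and its pseudometric are
$$\cost(f)=\sup_\mu\sum_{i=1}^m\mu(\{f_i\neq0\}),\qquad d_f(x,y)=\sum_{\gamma\in\Gamma}(2\abs S)^{-\abs\gamma}\sum_{i=1}^m\abs{f_i(\gamma x)-f_i(\gamma y)}.$$
The terms $f$-open, $f$-closed and $f$-continuous refer to $d_f$. For $g\in\Gamma$, put
$$\Fix_g(f)=\{x\in X:d_f(gx,x)=0\}.$$
\end{defn}

The pseudometric $d_f$ is continuous, and the associated metric space is the factor of $X$ generated by $f$. Neither its topology nor the closed set $\Fix_g(f)$ depends on $S$. Appending functions to $f$ increases $d_f$, and
\begin{equation}\label{Lip}
d_f(\gamma x,\gamma y)\leq(2\abs S)^{\abs\gamma}d_f(x,y).
\end{equation}

The first lemma says that the cost bounds the average order of fine covers. This averaged notion of dimension is studied by Meyerovitch in \cite{Mey}.

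\begin{lem}\label{cover}
Let $f$ be a code and $\eta>0$. There is a finite $f$-continuous partition of unity $(\psi_v)$ on $X$ such that each set $\{\psi_v>0\}$ has $d_f$-diameter less than $\eta$, and
$$\int\big(\abs{\{v:\psi_v(x)>0\}}-1\big)\,d\mu(x)\leq\cost(f)\quad\text{for all }\mu.$$
\end{lem}

\begin{proof}
Choose a finite set $W\subseteq\Gamma$ and $\delta>0$ such that $d_f(x,y)<\eta/2$ whenever $\abs{f_i(\gamma x)-f_i(\gamma y)}\leq2\delta$ for all $i$ and all $\gamma\in W$. Choose disjoint nondegenerate closed intervals $I_\gamma\subseteq(0,\delta)$, $\gamma\in W$. Let $\sigma_\gamma:\Real\to\Real$ be continuous and nondecreasing, integer-valued outside $I_\gamma+\delta\Int$, and such that $\sigma_\gamma(t+\delta)=\sigma_\gamma(t)+1$. Put
$$\Phi(x)=\big(\sigma_\gamma(f_i(\gamma x))\big)_{1\leq i\leq m,\ \gamma\in W}.$$
For an integer vector $v$, let $\psi_v(x)$ be the Lebesgue measure of the set of $t\in[0,1)$ with $\lfloor\Phi(x)+(t,\dots,t)\rfloor=v$, where the integer part is taken in each coordinate. These functions form an $f$-continuous partition of unity, and only finitely many are nonzero.

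If $\psi_v(x)>0$, then $\|\Phi(x)-v\|_\infty<1$. This gives the bound on the diameter. As $t$ runs through $[0,1)$, only the non-integer coordinates of $\Phi(x)$ cause a jump, and each causes one. Hence, by invariance of $\mu$, the integral is at most
$$\sum_i\sum_{\gamma\in W}\mu(\{f_i\in I_\gamma+\delta\Int\})\leq\sum_i\mu(\{f_i\neq0\}).\qedhere$$
\end{proof}

The second lemma turns approximate stabilizers into subgroups.

\begin{lem}\label{subgroup}
For every finite set $E\subseteq\Gamma$ there is $\Lambda\geq1$ with the following property. Let $f$ be any code, $x\in X$ and $\eta>0$. Let $L$ be the subgroup generated by
$$\{t^{-1}t':t,t'\in E,\ d_f(tx,t'x)<\eta/\Lambda\}.$$
If $t,t'\in E$ and $tL=t'L$, then $d_f(tx,t'x)<\eta$.
\end{lem}

\begin{proof}
Let $P\subseteq E\times E$ be nonempty and symmetric, and let $t,t'\in E$. Suppose that $t^{-1}t'$ lies in the subgroup generated by the elements $u^{-1}u'$, $(u,u')\in P$. Fix an expression $t'=t\,u_1^{-1}u_1'\cdots u_n^{-1}u_n'$ with $(u_i,u_i')\in P$. By the triangle inequality and \eqref{Lip},
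$$d_f(tx,t'x)\leq c\max_{(u,u')\in P}d_f(ux,u'x),$$
where $c$ depends on the expression but not on $f$ or $x$. There are finitely many triples $(P,t,t')$. Let $\Lambda\geq1$ bound all the resulting constants.
\end{proof}

The third lemma is the basic step of the construction. Near a given point it records information at no more than one of the places where $g$ acts almost trivially. This is why the cost does not depend on $\abs B$.

\begin{lem}\label{step}
Let $g\in\Gamma$, and let $\xi:X\to\Real^d$ be continuous with $\xi(gx)\neq\xi(x)$ for all $x$. Let $f$ be a code, $B\subseteq\Gamma$ a finite set, $C$ a closed subset of an open set $O\subseteq X$, and $\theta>0$. Then there are $\eta>0$ and a code $f'$, obtained by appending $d+1$ functions to $f$, such that
\begin{enumerate}
\item each appended function is nonzero on a set of measure at most $\mu(O)$, for every $\mu$;
\item if $x\in C$ and $Bx\cap\Fix_g(f)\neq\varnothing$, then there is $u\in B$ with
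$$d_f(gux,ux)<2\theta\quad\text{and}\quad d_{f'}(gux,ux)>\eta.$$
\end{enumerate}
\end{lem}

\begin{proof}
List $B=\{u_1,\dots,u_r\}$, and put $\rho_l(x)=d_f(gu_lx,u_lx)$. Define
$$a_l=\varphi_O\cdot(\theta-\rho_l)_+\prod_{l'<l}(\rho_{l'}-\theta)_+,\qquad a(y)=\sum_la_l(u_l^{-1}y),$$
and append $a,a\xi_1,\dots,a\xi_d$ to $f$. The sets $\{a_l>0\}$ are disjoint subsets of $O$, so (1) holds. If $a(y)>0$, then $y\notin\Fix_g(f')$: otherwise $a(gy)=a(y)$, and then $\xi(gy)=\xi(y)$.

Let $x$ be as in (2), and let $l$ be the first index with $\rho_l(x)\leq\theta$. Either $\rho_l(x)=\theta$, or $a_l(x)>0$. In both cases $d_{f'}(gu_lx,u_lx)>0$. So the compact set of all such $x$ is covered by the open sets
$$\bigcup_l\{x:\rho_l(x)<2\theta,\ d_{f'}(gu_lx,u_lx)>\eta\},\qquad\eta>0.$$
These increase as $\eta$ decreases, so one of them suffices.
\end{proof}

\subsection{Removing the stabilizers}

\begin{thm}\label{almost-free}
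Let $\Gamma$ be tame, and let $(X,\Gamma)$ be free with the marker property. For every $g\in\Gamma\setminus\{e\}$ and $\eps>0$, there is a code $f$ with
$$\cost(f)\leq\eps\quad\text{and}\quad\ocap(\Fix_g(f))\leq\eps.$$
\end{thm}

\begin{proof}
We may assume that $g\in S$. Let $h$ be as in the definition of tameness, and put $k=h+1$. By freeness, $X$ has a cover by open sets $W_1,\dots,W_d$ with $gW_i\cap W_i=\varnothing$. The map $\xi=(\varphi_{W_1},\dots,\varphi_{W_d})$ satisfies $\xi(gx)\neq\xi(x)$ for all $x$.

\medskip
\noindent{\em Step 1: the constants.}
Put $\eps'=\frac12(d+2)^{-k}\eps$. By the marker property, there are an open set $M$ with $\mu(M)\leq\eps'$ for all $\mu$, a closed set $M'\subseteq M$, and a ball $B$ with $BM'=X$. Put
$$p=\abs{B^2},\qquad\beta=\frac{\eps}{2(5p^2)^k}.$$
Choose $n$ such that
$$\Fol(n)\leq\exp_h(n),\qquad\beta n\geq1,\qquad\beta2^{\beta^2n}\geq2n,\qquad\beta2^n\geq2.$$
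Put $N_0=\beta n$ and $N_i=2^{\beta N_{i-1}}$. Then $\beta N_1\geq2n$. If $\beta N_i\geq2y$ with $y\geq n$, then $\beta N_{i+1}\geq\beta4^y\geq2\cdot2^y$. We may assume $\beta\leq1$, so $N_k\geq\exp_h(n)$. Hence there is a nonempty set $T\subseteq\Gamma$ with
\begin{equation}\label{T}
\abs T\leq N_k\quad\text{and}\quad N_0\abs{\partial T}\leq\beta\abs T.
\end{equation}

Next choose a finite set $F\subseteq\Gamma$ with $\abs F>\max\{N_0,1/\eps'\}$, and an open set $U$ with $\Gamma U=X$ whose $F$-translates are disjoint. The initial code is $f^{(0)}=(\varphi_U)$, and its cost is at most $\eps'$. There are $c>0$ and a finite set $B_0\subseteq\Gamma$ such that each $x\in X$ has some $t_0\in B_0$ with $\varphi_U(t_0x)\geq c$. For distinct $\gamma,\gamma'\in F$ one then has $\varphi_U(\gamma^{-1}\gamma't_0x)=0$. So there is $\eta_0>0$, independent of $x$, such that
\begin{equation}\label{seed}
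d_{f^{(0)}}(\gamma t_0x,\gamma't_0x)\geq\eta_0,\qquad\gamma,\gamma'\in F,\ \gamma\neq\gamma'.
\end{equation}
Let $\Lambda$ be the constant of Lemma \ref{subgroup} for
$$E=B^2T\cup gB^2T\cup FB_0.$$

\medskip
\noindent{\em Step 2: the code.}
We construct integers $0=J_0<J_1<\cdots<J_k$, codes $f^{(j)}$, $1\leq j\leq J_k$, each extending the previous one, and numbers $\eta_0\geq\eta_1\geq\cdots\geq\eta_{J_k}>0$. Write $d_j$ for $d_{f^{(j)}}$.

Suppose that everything has been constructed up to the index $J_{i-1}$. Put $c_{i-1}=\cost(f^{(J_{i-1})})$. Apply Lemma \ref{cover} to $f^{(J_{i-1})}$, and intersect the sets $\{\psi_v>0\}$ with $M$. This gives open sets $O_j$, $J_{i-1}<j\leq J_i$, with union $M$, such that
\begin{equation}\label{pieces}
\operatorname{diam}_{d_{J_{i-1}}}(O_j)<\frac{\eta_{J_{i-1}}}{\Lambda}\quad\text{and}\quad\sum_{J_{i-1}<j\leq J_i}\mu(O_j)\leq\eps'+c_{i-1}\quad\text{for all }\mu.
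\end{equation}
Choose closed sets $C_j\subseteq O_j$ which cover $M'$. For $j=J_{i-1}+1,\dots,J_i$ in turn, apply Lemma \ref{step} to $f^{(j-1)}$, $B$, $C_j\subseteq O_j$ and $\theta=\eta_{j-1}/(2\Lambda)$. This yields $f^{(j)}$ and $\eta_j$, and we may assume $\eta_j\leq\eta_{j-1}$.

By \eqref{pieces} and Lemma \ref{step}(1),
$$c_i+\eps'\leq c_{i-1}+(d+1)(\eps'+c_{i-1})+\eps'=(d+2)(c_{i-1}+\eps').$$
So the final code $f=f^{(J_k)}$ has cost at most $2(d+2)^k\eps'=\eps$.

\medskip
\noindent{\em Step 3: the fixed points.}
Fix $x\in X$, and put $Z=\{t\in T:tx\in\Fix_g(f)\}$. It is enough to show that $\abs Z\leq\eps\abs T$, for integration over $x$ then gives $\mu(\Fix_g(f))\leq\eps$ for all $\mu$.

Let $L_j$ be the subgroup which Lemma \ref{subgroup} associates with $f^{(j)}$, $x$ and $\eta_j$. Since $d_j$ increases and $\eta_j$ decreases, $L_0\supseteq L_1\supseteq\cdots\supseteq L_{J_k}$. For $t,t'\in E$,
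\begin{equation}\label{sandwich}
d_j(tx,t'x)<\eta_j/\Lambda\ \Longrightarrow\ tL_j=t'L_j\ \Longrightarrow\ d_j(tx,t'x)<\eta_j.
\end{equation}
Put $H_i=L_{J_i}$. By \eqref{seed} and \eqref{sandwich}, $[\Gamma:H_0]\geq\abs F>N_0$.

For $J_{i-1}<j\leq J_i$, let $K_j\subseteq\Gamma/L_j$ consist of the cosets $umL_j$ with $u\in B$, $m\in BZ$, $mx\in C_j$, and
$$d_{j-1}(gumx,umx)<\eta_{j-1}/\Lambda,\qquad d_j(gumx,umx)>\eta_j.$$
The elements $m$, $um$ and $gum$ lie in $E$. By \eqref{sandwich}, $g$ moves every point of $K_j$ and fixes its image in $\Gamma/L_{j-1}$. By \eqref{pieces} and \eqref{sandwich}, all $m\in BZ$ with $mx\in C_j$ lie in a single coset of $H_{i-1}$. So the image of $K_j$ in $\Gamma/H_{i-1}$ has at most $\abs B\leq p$ points. Thus the union $K^{(i)}\subseteq\Gamma/H_i$ of the preimages of the sets $K_j$ is $p$-split over $H_{i-1}$. Its image in $\Gamma/H_{i-1}$ is contained in that of $B^2Z$.Let $t\in Z$. Since $BM'=X$, there are $m\in Bt$ and $j$ with $J_{i-1}<j\leq J_i$ and $mx\in C_j$. The set $Bmx$ contains $tx\in\Fix_g(f)\subseteq\Fix_g(f^{(j-1)})$. By Lemma \ref{step}(2), there is $u\in B$ with $umL_j\in K_j$. Hence $tH_i\in B^2K^{(i)}$.

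Proposition \ref{tower} therefore applies, with the ball $B^2$. Together with \eqref{T}, it gives
$$\abs Z\leq2\beta(5p^2)^k\abs T=\eps\abs T.\qedhere$$
\end{proof}

\begin{rem}\label{why-tame}
The bound on the cost is multiplied by $d+2$ in each round. So the number of rounds has to be fixed before $M$, and hence before $n$. This is the only place where tameness is used.
\end{rem}

\section{Uniform Rokhlin property}\label{sec-URP}

To pass from almost free factors to towers, we follow the plan of Naryshkin (\cite{Nar}). First one colours most of $X$ with a number of colours which does not depend on the size of the error. Then one applies a local tiling rule. The first part is done here with Linial's colour reduction (\cite{Linial}).

Let $K\subseteq\Gamma\setminus\{e\}$ be finite, nonempty and symmetric. A set $O\subseteq X$ is {\em $K$-independent} if $\gamma O\cap O=\varnothing$ for all $\gamma\in K$.

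\begin{lem}\label{colours}
Let $(X,\Gamma)$ be as in Theorem \ref{almost-free}. There is $q_K\in\mathbb N$ such that, for every $\eps>0$, there are $q_K$ disjoint $K$-independent open sets, possibly empty, such that the complement of their union has orbit capacity less than $\eps$.
\end{lem}

\begin{proof}
For $q\in\mathbb N$, put $D=\lfloor q^{1/4}\rfloor$ and $r=\abs KD$. We claim that there is $q_K$ such that, if $q>q_K$, then there is a family $\mathcal P$ of $\lfloor q/2\rfloor$ subsets of $\{1,\dots,q\}$ with the following property:
\begin{equation}\label{Linial}
\text{if $a\notin R$ and $\abs R\leq r$, then some $P\in\mathcal P$ contains $a$ and is disjoint from $R$.}
\end{equation}
Indeed, choose the subsets independently, including each element with probability $1/(r+1)$. One subset works for a given pair $(a,R)$ with probability at least $1/(3r+3)$. So \eqref{Linial} fails with probability at most $(q+1)^{r+1}\exp(-\lfloor q/2\rfloor/(3r+3))$, which tends to $0$ as $q\to\infty$.

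Let $b>0$. By concatenating codes from Theorem \ref{almost-free}, one obtains a code $f$ such that $\cost(f)<b$ and such that $Y_0=\bigcup_{\gamma\in K}\Fix_\gamma(f)$ has orbit capacity less than $b$. Call a pair $(q,\delta)$ {\em attainable} if there are $q$ sets, each $f$-open and $K$-independent, such that the complement of their union has orbit capacity less than $\delta$. The set $X\setminus Y_0$ is a countable union of $K$-independent $d_f$-balls. By Remark \ref{Dini}, $(q,b)$ is attainable for some $q$.

Suppose that $O_1,\dots,O_q$ attain $(q,\delta)$. By Remark \ref{Dini}, there is an $f$-closed set $Y\subseteq\bigcup_aO_a$ with $\ocap(X\setminus Y)<\delta$. Take the partition of unity of Lemma \ref{cover} so fine that each set $\{\psi_v>0\}$ which meets $Y$ lies in some $O_a$. Assign each such $v$ to one such $a$, and let $\chi_a$ be the sum of the functions assigned to $a$. Put
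$$V_a=\{\chi_a>\tfrac1{2q}\}\subseteq C_a=\{\chi_a\geq\tfrac1{2q}\}\subseteq O_a,\qquad n(x)=\abs{\{a:x\in C_a\}}.$$
The sets $V_a$ cover $Y$. The function $n$ is upper semicontinuous, and $\int(n-1)_+\,d\mu\leq b$. Hence
\begin{equation}\label{Markov}
\ocap(\{n>l\})\leq b/l,\qquad l=1,2,\dots.
\end{equation}

If $q>q_K$, consider the $f$-open sets
$$O_P'=\bigcup_{a\in P}V_a\ \setminus\ \bigcup_{\gamma\in K}\bigcup_{a\in P}\gamma^{-1}C_a,\qquad P\in\mathcal P.$$
They are $K$-independent. Let $x\in V_a$, and suppose that $n(\gamma x)\leq D$ for all $\gamma\in K$. The set $R=\{a':Kx\cap C_{a'}\neq\varnothing\}$ has at most $r$ elements, and $a\notin R$ because $O_a$ is $K$-independent. By \eqref{Linial}, $x$ lies in some $O'_P$. So the pair
$$\big(\lfloor q/2\rfloor,\ \delta+\abs Kb/\lfloor q^{1/4}\rfloor\big)$$
is attainable.

Repeat this until the number of sets is at most $q_K$. The reciprocals $1/\lfloor q^{1/4}\rfloor$ which occur have sum at most $2\sum_{i\geq0}2^{-i/4}<13$. Thus $(q_K,(1+13\abs K)b)$ is attainable. Form $V_a$ and $C_a$ for this last pair. The open sets $V_a\setminus\bigcup_{a'\neq a}C_{a'}$ are disjoint and $K$-independent. By \eqref{Markov} with $l=1$, they miss a set of orbit capacity less than $(2+13\abs K)b$. Since $b$ is arbitrary, the lemma follows.
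\end{proof}

\begin{thm}\label{main-URP}
Let $\Gamma$ be tame. Every free system $(X,\Gamma)$ with the marker property, and in particular every free minimal system, has the (URP).
\end{thm}

\begin{proof}
Let $K_1\subseteq K_2\subseteq\cdots$ be nonempty finite symmetric sets with union $\Gamma\setminus\{e\}$, and put $q_n=\max\{q_{K_n},\abs{K_n}+1\}$. Let
$$\Omega=\prod_n\big\{\omega_n:\Gamma\to\{1,\dots,q_n\}\ :\ \omega_n(\gamma t)\neq\omega_n(t)\text{ for all }\gamma\in K_n,\ t\in\Gamma\big\},$$
with the action $(\gamma\omega)_n(t)=\omega_n(t\gamma)$. Since $q_n>\abs{K_n}$, every partial colouring which satisfies the constraints extends, one point at a time, to all of $\Gamma$. So $\Omega$ is a nonempty zero-dimensional compact metrizable space, and the action is free.

Let $(K,\eps)$ be given. By Theorem \ref{KS}, $\Omega$ has disjoint towers with closed bases $B_1,\dots,B_r$ and $(K,\eps)$-invariant shapes $\Gamma_1,\dots,\Gamma_r$, whose complement has orbit capacity less than $\eps/2$. After a slight enlargement, the bases are clopen. Choose a nonempty finite set $T\subseteq\Gamma$ such that, for every $\omega$, fewer than $\eps\abs T/2$ of the points $t\omega$, $t\in T$, lie outside the towers. Choose $n_0$ and a finite set $W\subseteq\Gamma$ such that membership in each $B_i$ depends only on the values $\omega_n(t)$ with $n\leq n_0$ and $t\in W$. Put $W'=\bigcup_iW\Gamma_i^{-1}$.

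By Lemma \ref{colours}, there are an open set $X_0\subseteq X$ with
$$\ocap(X\setminus X_0)<\frac{\eps}{2\abs{W'}}$$
and locally constant functions $c_n:X_0\to\{1,\dots,q_n\}$, $n\leq n_0$, such that $c_n(\gamma x)\neq c_n(x)$ whenever $\gamma\in K_n$ and $x,\gamma x\in X_0$. For each $x\in X$, choose $\omega^x\in\Omega$ with $\omega^x_n(t)=c_n(tx)$ whenever $n\leq n_0$ and $tx\in X_0$. Define
$$V_i=\{x\in X:Wx\subseteq X_0,\ \omega^x\in B_i\}.$$
This set is open and does not depend on the choices. Moreover, $tx\in V_i$ if and only if $Wtx\subseteq X_0$ and $t\omega^x\in B_i$.

In particular, $x\in\gamma V_i$ implies $\omega^x\in\gamma B_i$. So the sets $\gamma V_i$, $\gamma\in\Gamma_i$, $1\leq i\leq r$, are disjoint. If $W'tx\subseteq X_0$ and $t\omega^x$ lies in the towers of $\Omega$, then $tx$ lies in one of these sets. Average over $t\in T$ and integrate over $x$. It follows that the complement of the new towers, which is closed, has orbit capacity at most $\eps/2+\abs{W'}\,\ocap(X\setminus X_0)<\eps$.
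\end{proof}

\section{Gradient flows and comparison of open sets}

In this section, the (COS) is deduced from the (URP) when $\Gamma$ is Liouville. A closed set will be moved into an open set along a gradient flow. Rounding a flow to integers causes an error on every edge, so inside a tower we keep all the mass at the base instead. Errors then occur only on a small set which is known in advance, and the flow can be chosen so as to carry them away too.

Denote by $\mathcal U$ the set of upper semicontinuous functions $X\to\{0,1,2,\dots\}$, and put $(\gamma f)(x)=f(\gamma^{-1}x)$. For $f\in\mathcal U$ and an open set $B$, write $f\prec B$ if $f\leq\sum_i1_{O_i}$ for finitely many open sets $O_i$ which have pairwise disjoint translates $\gamma_iO_i\subseteq B$. Thus $1_A\prec B$ means $A\prec B$. The next lemma is a variant of the type semigroup calculus in \cite[Section 3.1]{Nar}.

\begin{lem}\label{translate}
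Let $f_1,f_2\in\mathcal U$ and $\gamma\in\Gamma$. If $f_1+f_2\prec B$, then $\gamma f_1+f_2\prec B$.
\end{lem}

\begin{proof}
It suffices to prove the following. If $f_1+f_2\leq\sum_{i=1}^n1_{O_i}$, then each $O_i$ has disjoint open subsets $O_i'$, $O_i''$ such that $f_1\leq\sum_i1_{O_i'}$ and $f_2\leq\sum_i1_{O_i''}$. One can then use the sets $\gamma O_i'$ and $O_i''$.

Use induction on $n$, the case $n=0$ being trivial. Put $u=\sum_{i<n}1_{O_i}$. The set $Z=\{f_1+f_2\geq u+1\}$ is closed and is contained in $O_n$. On $Z$ one has $f_1=u+1-f_2$. So $f_1|_Z$ is lower semicontinuous as well as upper semicontinuous, and the sets $Z\cap\{f_1\geq1\}$ and $Z\cap\{f_1=0\}$ are closed. Let $O_n',O_n''\subseteq O_n$ be disjoint open neighbourhoods of them. The functions $(f_1-1_{O_n'})_+$ and $(f_2-1_{O_n''})_+$ belong to $\mathcal U$, and their sum is at most $u$. Apply the induction hypothesis to them.
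\end{proof}

Consider a finite list of functions in $\mathcal U$, called {\em accounts}. Let $l$ and $u$ be integer-valued functions with $0\leq l\leq u$, where $l$ is lower semicontinuous and $u$ is upper semicontinuous. A {\em move along $\gamma$} replaces one account $f$ by $(f-l)_+$, and then adds $\gamma u$ to one account, possibly the same one. Since $f\leq(f-l)_++u$, Lemma \ref{translate} gives:
\begin{equation}\label{backwards}
\text{if the sum of the accounts is $\prec B$ after a move, then it was so before.}
\end{equation}
Two kinds of move are associated with a continuous function $a\geq0$, the {\em amplitude}.
\begin{itemize}
\item The {\em upper} move has $l=\lceil a\rceil$ and $u=\lfloor a\rfloor+1_{\supp a}$. So $l\geq a$ and $u\leq a+1_{\supp a}$.
\item The {\em lower} move has $l=(\lceil a\rceil-1)_+$ and $u=\lfloor a\rfloor$. So $l\geq a-1_{\supp a}$ and $u\leq a$.
\end{itemize}

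From now on, let $\nu$ be a measure as in the definition of the Liouville property, let $S$ be its support, and put $(Pw)(x)=\sum_{s\in S}\nu(s)w(sx)$.

\begin{lem}\label{potential}
Let $w:X\to\Real$ be continuous with $\int w\,d\mu<0$ for all $\mu$. There is a continuous function $h:X\to\Real$ with $h-Ph\geq w$.
\end{lem}

\begin{proof}
Let $\lambda$ be a $P$-invariant probability measure on $X$. For $\varphi\in\mathrm C(X)$, the function $\gamma\mapsto\int\varphi(\gamma x)\,d\lambda(x)$ is bounded and harmonic, hence constant. So $\lambda$ is $\Gamma$-invariant.

Put $w_n=\frac1n\sum_{j<n}P^jw$. Then $w_n\leq0$ for some $n$. Otherwise, a weak* limit of Ces\`aro averages of point masses would be a $P$-invariant measure $\lambda$ with $\int w\,d\lambda\geq0$. For this $n$, the function $h=\frac1n\sum_{j<n}\sum_{i<j}P^iw$ satisfies $h-Ph=w-w_n\geq w$.
\end{proof}

\begin{thm}\label{comparison}
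Let $\Gamma$ be Liouville, let $(X,\Gamma)$ have the (URP), and put $c=3\abs S+4$. If $A$ is closed, $B$ is open, and $c\mu(A)<\mu(B)$ for all $\mu$, then $A\prec B$. In particular, $(X,\Gamma)$ has the (COS).
\end{thm}

\begin{proof}
The last statement, with $\lambda=1/c$ and $m=1$, follows from the first by applying \eqref{to-Cuntz} to the functions $(\varphi_E-\eps)_+$.

\medskip
\noindent{\em Step 1: towers, sources and sinks.}
By Remark \ref{Dini}, there are $\eps>0$ and continuous functions $\sigma_0\geq c1_A$ and $\tau_0:X\to[0,1]$ with $\supp\tau_0\subseteq B$, such that $\int(\sigma_0-\tau_0)\,d\mu<-3\eps$ for all $\mu$.

Take towers with closed bases $B_i$ and shapes $\Gamma_i$, $1\leq i\leq r$. Choose open sets $V_i\supseteq B_i$ such that all the levels $\gamma V_i$, $\gamma\in\Gamma_i$, are still disjoint. Choose continuous $\chi_i,\kappa_i:X\to[0,1]$ with supports in $V_i$, such that $\chi_i=1$ on an open neighbourhood $W_i$ of $B_i$, and $\kappa_i=1$ on $\supp\chi_i$. Define continuous functions $\chi$ and $\kappa$, vanishing off the levels, by
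$$\chi(\gamma v)=\chi_i(v),\quad\kappa(\gamma v)=\kappa_i(v),\qquad v\in V_i,\ \gamma\in\Gamma_i.$$
Consider the closed set
$$\Omega=X\setminus\bigcup_i\bigcup\{\gamma W_i:\gamma\in\Gamma_i,\ S\gamma\subseteq\Gamma_i\}.$$
By the (URP), the towers can be chosen so that $\ocap(\Omega)<\eps/c$. Choose a continuous $\sigma_1\geq c1_\Omega$ with $\int\sigma_1\,d\mu<\eps$ for all $\mu$. Put $\sigma=\sigma_0+\sigma_1$ and $\tau=\chi\tau_0\geq\tau_0-1_\Omega$. Then
$$\sigma\geq c1_{A\cup\Omega}\quad\text{and}\quad\int(\sigma-\tau+\eps)\,d\mu<0\quad\text{for all }\mu.$$

\medskip
\noindent{\em Step 2: the flow.}
By Lemma \ref{potential}, there is a continuous $h$ with $h-Ph\geq\sigma-\tau+\eps$. Define the flow from $x$ to $sx$, and its divergence, by
$$F_s(x)=\nu(s)\big(h(x)-h(sx)-\eps\big)_+,\qquad\dv F(x)=\sum_{s\in S}\big(F_s(x)-F_s(s^{-1}x)\big).$$
Since $\nu$ is symmetric, $\dv F\geq h-Ph-\eps\geq\sigma-\tau$.

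Write $F=F'+F''$, where $F''_s(\gamma v)=\chi_i(v)F_s(\gamma v)$ if $v\in V_i$ and $\gamma,s\gamma\in\Gamma_i$, and $F''_s=0$ elsewhere. Both parts are continuous and nonnegative, and
\begin{equation}\label{off-Omega}
F_s'(x)=F_s'(s^{-1}x)=0,\qquad x\notin\Omega,\ s\in S.
\end{equation}
Put $E=\kappa\cdot(\dv F'-\sigma)$. At a point where $\kappa<1$, one has $\tau=\dv F''=0$, and so $\dv F'\geq\sigma$. Considering the cases $\kappa=1$ and $\kappa<1$, one obtains
\begin{equation}\label{E}
\dv F'-E\geq\sigma\quad\text{and}\quad-E\leq\dv F''+\tau.
\end{equation}
Also $E\leq0$ on $X\setminus\Omega$, by \eqref{off-Omega}.

\medskip
\noindent{\em Step 3: the moves.}
Use accounts $f_0,f_1,\dots,f_r$, starting with $f_0=1_A$ and $f_1=\cdots=f_r=0$. Put $H=7h/\eps$ and $\lambda_n=(1-\abs{H-n})_+$, $n\in\Int$, so that $\sum_n\lambda_n=1$. Go through the integers $n$ in {\em decreasing} order. At time $n$, do the following, in this order:
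\begin{enumerate}
\item[(a)] for each $i$ and $\gamma\in\Gamma_i$, a lower move from $f_0$ to $f_i$ along $\gamma^{-1}$, with amplitude $\lambda_nE_-1_{\gamma V_i}$;
\item[(b)] for each $i$ and $\gamma\in\Gamma_i$, an upper move from $f_i$ to $f_0$ along $\gamma$, with amplitude $\gamma^{-1}(\lambda_nE_+1_{\gamma V_i})$;
\item[(c)] for each $s\in S$, an upper move from $f_0$ to $f_0$ along $s$, with amplitude $\lambda_{n+3}F'_s$.
\end{enumerate}
The amplitudes are continuous because $\supp\kappa_i\subseteq V_i$, and only finitely many are nonzero. By \eqref{backwards}, it suffices to show that the final sum of the accounts is $\prec B$.

\medskip
\noindent{\em Step 4: the account $f_0$ ends at zero.}
If $x\notin A\cup\Omega$, then $f_0(x)$ starts at zero and nothing is ever added to it.

Let $x\in A\cup\Omega$. If $y\in\supp F_s'$, then $H(y)\geq H(sy)+7$. Hence the moves (c) add to $f_0(x)$ only at times $n\geq H(x)+3$. The moves (a) and (b) affect $f_0(x)$ only when $\abs{n-H(x)}\leq1$. The moves (c) subtract from it only at times $n\leq H(x)-2$. So these three phases occur one after another. Note also that a point belongs to $\supp\lambda_n$ for at most three values of $n$.

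After the first phase,
$$f_0(x)\leq y_1:=1+\sum_sF'_s(s^{-1}x)+3\abs S.$$
In the second phase, only the moves (a) affect $f_0(x)$ if $E(x)<0$, and only the moves (b) do if $E(x)\geq0$. In either case, afterwards $f_0(x)\leq(y_1+E(x)+3)_+$. After the third phase, by \eqref{E},
$$f_0(x)\leq\Big(y_1+E(x)+3-\sum_sF'_s(x)\Big)_+=\big(c+E(x)-\dv F'(x)\big)_+\leq(c-\sigma(x))_+=0.$$

\medskip
\noindent{\em Step 5: the other accounts.}
Let $i\geq1$. The account $f_i$ always vanishes off $V_i$. Let $v\in V_i$. At time $n$, its value $y=f_i(v)$ is replaced by a number which is at most
$$\Big(y-\sum_{\gamma\in\Gamma_i}\lambda_n(\gamma v)E(\gamma v)\Big)_+.$$
Put $\Lambda_t=\sum_{n\leq t}\lambda_n$. Iterating, one sees that the final value satisfies
$$f_i(v)\leq\max_{t\in\Int}\Big(-\sum_{\gamma\in\Gamma_i}\Lambda_t(\gamma v)E(\gamma v)\Big)_+.$$
Now $\Lambda_t$ takes values in $[0,1]$ and is a nonincreasing function of $h$. The flow $F''$ neither enters nor leaves the set $\Gamma_iv$, and $h$ decreases along it. Therefore
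$$\sum_{\gamma\in\Gamma_i}\Lambda_t(\gamma v)\dv F''(\gamma v)=\sum_{\gamma\in\Gamma_i}\sum_{s\in S}F''_s(\gamma v)\big(\Lambda_t(\gamma v)-\Lambda_t(s\gamma v)\big)\leq0.$$
By \eqref{E}, it follows that $f_i(v)\leq\sum_{\gamma\in\Gamma_i}\tau(\gamma v)$.

Put $D_{i,\gamma}=\gamma(\supp\chi_i)\cap\supp\tau_0$. We have shown that the final sum of the accounts is at most $\sum_i\sum_{\gamma\in\Gamma_i}\gamma^{-1}1_{D_{i,\gamma}}$. The sets $D_{i,\gamma}$ are disjoint closed subsets of $B$, so they have disjoint open neighbourhoods in $B$. Hence this sum is $\prec B$.
\end{proof}

\section{Comparison radius and mean topological dimension}

\begin{cor}\label{cor-tame}
Let $\Gamma$ be tame, and let $(X,\Gamma)$ be free and minimal.
\begin{enumerate}
\item The system has the small boundary property if and only if $\mdim(X,\Gamma)=0$.
\item One has $\rc(\CX)\geq\frac12\mdim(X,\Gamma)$, with equality if the system has the (COS).
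\item If $\CX$ is $\mathcal Z$-stable, then the system has the small boundary property.
\end{enumerate}
\end{cor}

\begin{proof}
Statements (1) and (2) follow from Theorem \ref{main-URP} and Theorem \ref{known}. If the simple nuclear algebra $\CX$ is $\mathcal Z$-stable, then it has strict comparison (\cite{Ror}), so its radius of comparison is zero. Thus (3) follows from (2) and (1).
\end{proof}

\begin{thm}\label{main-PT}
Let $\Gamma$ be tame and Liouville, and let $(X,\Gamma)$ be free and minimal. Then
$$\rc(\CX)=\frac12\mdim(X,\Gamma)\quad\text{in }[0,\infty],$$
and $\CX$ has stable rank one. Moreover, the following are equivalent:
\begin{enumerate}
\item $\mdim(X,\Gamma)=0$;
\item $(X,\Gamma)$ has the small boundary property;
\item $\CX$ has strict comparison;
\item $\CX$ is $\mathcal Z$-stable.
\end{enumerate}
\end{thm}

\begin{proof}
The system has the (URP) by Theorem \ref{main-URP}, and the (COS) by Theorem \ref{comparison}. Theorem \ref{known} gives the equality, the stable rank, the equivalence of (1) and (2), and the implication from (1) to (4). By \cite{Ror}, (4) implies (3). By the equality, (3) implies (1).
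\end{proof}

\begin{cor}
Let $\Gamma$ be tame and Liouville, and let $(X,\Gamma)$ be free with the marker property. Then $(X,\Gamma)$ has dynamical comparison. If $M\in\mathbb N$ and $\mdim(X,\Gamma)<M/2$, then it embeds in the shift on $([0,1]^M)^\Gamma$.
\end{cor}

\begin{proof}
Let $U$ be open with $\Gamma U=X$. Then $\inf_\mu\mu(U)>0$. By Theorem \ref{main-URP}, there are open towers with arbitrarily invariant shapes whose complement $A$ has arbitrarily small orbit capacity. By Theorem \ref{comparison}, $A\prec U$ once this capacity is small enough. Now apply Theorem \ref{known}(4).
\end{proof}

\end{document}
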